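\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\dom}{\mathscr{D}}
\newcommand{\test}{\mathscr{T}}
\newcommand{\Av}{\mathbf{A}}
\newcommand{\av}{\mathbf{a}}
\newcommand{\Qv}{\mathbf{Q}}
\newcommand{\jv}{\mathbf{j}}
\newcommand{\hex}{h_{\mathrm{ex}}}
\newcommand{\Hc}{H_{\mathrm{c}}}
\newcommand{\np}{\nabla^{\perp}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title{The Meissner State of Type I Superconductors\\ up to the Thermodynamic Critical Field}
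\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A long cylinder of type I superconducting material in an axial magnetic field is expected to remain in the vortex-free Meissner state until the field reaches the thermodynamic critical value $\Hc$. We prove this within Ginzburg-Landau theory, for every $\kappa\le 1/\sqrt2$ and every bounded, simply connected Lipschitz cross-section, with no asymptotic assumption. For any applied field bounded by $\Hc$, constant or not, the ground state is unique up to gauge and its order parameter satisfies $|\psi|^3\ge 1/2$ everywhere. We also obtain a stability inequality whose constants do not depend on the sample. The threshold is optimal: in any larger constant field, the mean superconducting density tends to zero as the sample is dilated. The proof combines an energy decoupling around the Meissner state with a new pointwise bound on that state and an associated Hardy inequality.
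\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

A superconductor expels a weak magnetic field from its interior. This is the \emph{Meissner effect}, and materials are classified by the way in which it ends. In a long cylinder of type II material, a growing axial field enters in the form of quantized vortices well before superconductivity is lost. In a type I material the equilibrium state should contain neither vortices nor normal domains until the field reaches the thermodynamic critical value $\Hc$, at which a large sample turns normal.

This picture goes back to Ginzburg and Landau \cite{GL} and Abrikosov \cite{Ab}, and it is standard in the physics literature \cite{dG,Ti}. The usual justification compares the energy densities of the two homogeneous phases and observes that, in a type I material, an interface between them has positive energy. The purpose of this paper is to derive the type I picture from Ginzburg-Landau (GL) theory, for samples of arbitrary size and cross-section.

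Let $\Omega\subset\R^2$ be the cross-section, a bounded, simply connected Lipschitz domain. With the penetration depth as unit of length, the Gibbs energy is
\begin{equation}\label{GL}
\G[\psi,\Av]=\int_\Omega\Big\{|(\nabla-i\Av)\psi|^2+\frac{\kappa^2}{2}\big(1-|\psi|^2\big)^2+(\curl\Av-\hex)^2\Big\}.
\end{equation}
Here $\psi$ is the complex order parameter, $\Av$ is the vector potential and $\kappa>0$ is the GL parameter. The applied field $\hex\in L^\infty(\Omega;\R)$ need not be constant. Type I materials correspond to $\kappa<1/\sqrt2$, the value $\kappa=1/\sqrt2$ is called self-dual, and
\begin{equation}
\Hc=\kappa/\sqrt2 .
\end{equation}
The question is whether, for $\kappa\le1/\sqrt2$ and $|\hex|\le\Hc$, the minimizer of \eqref{GL} is unique and free of zeros. Earlier work falls into the following groups.

\begin{itemize}
\item \emph{Samples without boundary.} In a periodic setting the Meissner state is the constant configuration $(1,0)$, and its minimality follows from Bogomolny's identity \cite{Bo,JT}. Dutour \cite[Theorem 7]{Du} obtained in this way the type I phase diagram of Abrikosov's periodic model, with a transition exactly at $\Hc$. This is the result closest to ours.

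\item \emph{Extreme type II materials.} As $\kappa\to\infty$ in a fixed smooth domain, minimizers are vortex-free up to a first critical field of order $\log\kappa$ \cite{SS1,SS2}, and the Meissner solution is unique and stable in a suitable sense \cite{Se,BCM}. There are versions in three dimensions and with pinning \cite{Ro1,DR,Ro2}. All of these results require $\kappa$ to be large.

\item \emph{Special geometries and numerics.} One-dimensional solutions in films have been analyzed in detail, see for instance \cite{BH}. Uniqueness and symmetry in small domains are studied in \cite{ADa}. For cross-sections of moderate size, bifurcation diagrams were computed numerically in \cite{ADu}.

\item \emph{The intermediate state.} For type I plates in a perpendicular field, the scaling of the minimal energy and a limiting branched transport problem were derived in \cite{COS,CGOS}. In that geometry flux is forced through the sample.
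\end{itemize}

To our knowledge the question has remained open for general bounded samples. The difficulty comes from the boundary. Screening currents flow along it, so the Meissner state solves a nonlinear system and is not explicit. Bogomolny's identity then determines the minimal energy only up to an error of the order of the perimeter, and a single vortex costs far less than that. At the self-dual point with $\hex=\Hc$, a vortex far from the boundary costs almost nothing. An exact comparison with the Meissner state is therefore needed.

\subsection{The Variational Problem}

We write $\np=(-\partial_2,\partial_1)$ and $\curl\Av=\partial_1A_2-\partial_2A_1$. Integrals are over $\Omega$ unless indicated otherwise. We minimize $\G$, with values in $[0,\infty]$, on
\begin{equation}
\dom:=H^1(\Omega;\C)\times X,\qquad X:=\big\{\Av\in L^2(\Omega;\R^2):\ \curl\Av\in L^2(\Omega)\big\}.
\end{equation}
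Replacing $\psi$ by $\psi/\max(1,|\psi|)$ does not increase the first term of \eqref{GL}, and it strictly decreases the second unless $|\psi|\le1$. It is thus enough to consider configurations with $|\psi|\le1$, and every minimizer is of this kind. On such configurations $\G$ is invariant under the gauge transformations
\begin{equation}\label{gauge}
(\psi,\Av)\mapsto(e^{i\chi}\psi,\Av+\nabla\chi),\qquad\chi\in H^1(\Omega;\R).
\end{equation}

Since $\Omega$ is simply connected and Lipschitz, every curl-free field in $L^2(\Omega;\R^2)$ is the gradient of an $H^1$ function \cite[Chapter I, Theorem 2.9]{GR}. In particular, any $\Av\in X$ is gauge equivalent to $\np$ of the Newtonian potential of $\mathbf 1_\Omega\curl\Av$, which belongs to $H^1(\Omega;\R^2)$. Minimizing on $\dom$ is therefore equivalent to minimizing on the customary space $H^1\times H^1$, and minimizers exist by the direct method.

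\subsection{Below $\Hc$: Uniqueness and Absence of Vortices}

Our only assumption on the applied field is
\begin{equation}\label{hyp}
h:=\|\hex\|_{L^\infty(\Omega)}\le\min\big\{\Hc,\tfrac12\big\}.
\end{equation}
For $\kappa\le1/\sqrt2$ this says exactly that $|\hex|\le\Hc$.

\begin{teo}[\textbf{The ground state is the Meissner state}]\label{teo:main}\mbox{}\\
Let $\Omega$ be a bounded, simply connected Lipschitz domain, let $\kappa>0$ and assume \eqref{hyp}. Then $\G$ has a unique minimizer up to the gauge transformations \eqref{gauge}. It can be written as $(f,\Qv)$ with $f$ real, and, setting $F:=\hex-\curl\Qv$, one has
\begin{equation}\label{lower}
\tfrac12\le\tfrac23\big(1-h^2\big)+2F^2\le f^3\le1\qquad\text{a.e.\ in }\Omega.
\end{equation}
In particular, if $\kappa\le1/\sqrt2$ and $|\hex|\le\Hc$, every minimizer satisfies $|\psi|\ge2^{-1/3}$.
\end{teo}

The modulus of a minimizer is continuous in $\Omega$ by elliptic regularity, so the last bound holds at every point. The proof also shows how much energy it costs to leave the Meissner state.

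\begin{teo}[\textbf{Stability}]\label{teo:stab}\mbox{}\\
Under the assumptions of Theorem \ref{teo:main}, every $(\psi,\Av)\in\dom$ with $|\psi|\le1$ satisfies
\begin{equation}\label{stab}
\G[\psi,\Av]-\G[f,\Qv]\ge\big(\Hc^2-h^2\big)\int\big(f^2-|\psi|^2\big)^2+\int\Big(\curl\Av-\hex+F\,\frac{|\psi|^2}{f^2}\Big)^2 .
\end{equation}
\end{teo}

\begin{rem}[\textit{Three-dimensional competitors}]\mbox{}\\
On $\Omega\times(0,L)$, with an axial applied field independent of $x_3$, the three-dimensional GL energy is at least the integral over $x_3$ of the energies \eqref{GL} of the horizontal slices. The $x_3$-independent Meissner state therefore minimizes it too, and every minimizer has $|\psi|=f$. Curved vortex lines and vortex loops are thus also excluded.
\end{rem}

\begin{rem}[\textit{Scope}]\mbox{}\\
For $\kappa>1/\sqrt2$ the theorems cover $|\hex|\le1/2$ in every domain. We do not claim that this range is optimal; for a fixed smooth domain and large $\kappa$, the results of \cite{SS1} reach higher fields. The theorems concern global minimizers and do not rule out metastable states.
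\end{rem}

We now describe the main steps of the proof. Suppose that a vortex-free critical point $(f,\Qv)$ is given. Write a competitor as $\psi=fu$, $\Av=\Qv+\av$, and put
\[
D=\nabla-i\av,\qquad v=1-|u|^2,\qquad\mu=2\im\big(\overline{D_1u}\,D_2u\big).
\]
By the second GL equation, $F$ is a potential function for the Meissner current, and it vanishes on $\partial\Omega$. An integration by parts then gives the exact formula
\begin{equation}\label{decoupling}
\G[\psi,\Av]-\G[f,\Qv]=\int\Big\{f^2|Du|^2-2F\mu+\big(\Hc^2f^4-F^2\big)v^2+(\curl\av-Fv)^2\Big\}.
\end{equation}
Decoupling an energy by dividing out a positive solution is due to Lassoued and Mironescu \cite{LM}. Splittings around an approximate Meissner state are a basic tool for large $\kappa$ \cite{BR,SS2}, and the last square in \eqref{decoupling} is a weighted form of Bogomolny's.

Since $|\mu|\le|Du|^2$, the first two terms have a nonnegative sum wherever $2|F|\le f^2$. Such a pointwise comparison of a potential function with the density was used for rotating condensates in \cite{AJR,CPRY} and for surface superconductivity in \cite{CR}.

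In the type I range a pointwise comparison is not enough, because the coefficient $\Hc^2f^4-F^2$ cannot be expected to be nonnegative. To see why, take $\hex=\Hc$ and linearize the GL equations at a large distance $d$ from a flat boundary. One finds that $\Hc-F$ decays like $e^{-d}$, while $1-f$ decays only like $e^{-\sqrt2\kappa d}$. For $\kappa<1/\sqrt2$ this heuristic computation predicts a \emph{negative} coefficient throughout the bulk. The deficit has to be compensated by the gradient of $v$.

We achieve this with the auxiliary function
\begin{equation}\label{w}
w:=f^3-2F^2-\tfrac23\big(1-h^2\big).
\end{equation}
It is chosen so that all gradient terms in $-\dive(f^{-2}\nabla w)$ combine into the single expression $(4f-3)f^{-3}|\nabla F|^2$, which is nonnegative when $f\ge3/4$. Moreover $w$ satisfies a Neumann condition, so the geometry of $\partial\Omega$ never enters.

The resulting differential inequality is used twice. First, it gives $w\ge0$ for the minimizer of the vortex-free energy under the constraint $f\ge3/4$. As $2^{-1/3}>3/4$, the constraint is then inactive, which produces the Meissner solution together with \eqref{lower}. Second, it yields a Hardy inequality that compensates for the negative part of $\Hc^2f^4-F^2$, up to and including $h=\Hc$.

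\subsection{The Transition at $\Hc$}

For constant applied fields we complement Theorem \ref{teo:main} with estimates on both sides of $\Hc$. Let
\[
d(x):=\dist(x,\partial\Omega),\qquad\Sigma:=\{x\in\Omega:\ d(x)<1\}.
\]

\begin{teo}[\textbf{Field expulsion and its breakdown}]\label{teo:jump}\mbox{}\\
Let $\kappa\le1/\sqrt2$ and let $\hex\equiv h>0$. Let $(\psi,\Av)$ minimize $\G$ and set $B:=\curl\Av$.
\begin{enumerate}
\item If $h\le\Hc$, then $0\le B\le h$ and
\begin{equation}\label{below}
\int B\le3h|\Sigma|,\qquad\int_{\Omega\setminus\Sigma}e^{d-1}B^2\le4h^2|\Sigma|,\qquad\int\big(1-|\psi|^2\big)^2\le6|\Sigma| .
\end{equation}
\item If $h>\Hc$, then
\begin{equation}\label{above}
\int|\psi|^2\le\frac{h+2\Hc}{h-\Hc}\,|\Sigma|,\qquad\int(B-h)^2\le\kappa^2\int|\psi|^2 .
\end{equation}
\end{enumerate}
\end{teo}

\begin{rem}[\textit{Optimality}]\mbox{}\\
For the dilated domains $R\Omega$ the area grows like $R^2$, while $|\Sigma|=O(R)$. As $R\to\infty$, the averages of $(|\psi|^2,B)$ therefore tend to $(1,0)$ if $h\le\Hc$, and to $(0,h)$ if $h>\Hc$. Above $\Hc$ no positive lower bound on $|\psi|$ can hold uniformly in the sample, and in this sense the range of fields in Theorem \ref{teo:main} is optimal for every $\kappa\le1/\sqrt2$. Inserting the normal state $\psi=0$, $\curl\Av=h$ in \eqref{stab} and letting $R\to\infty$ shows that the constant $\Hc^2-h^2$ is optimal as well.
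\end{rem}

\subsection{Organization of the Paper}

Section \ref{sec:profile} constructs the Meissner solution and proves \eqref{lower}. In Section \ref{sec:min} we derive \eqref{decoupling}, prove the positivity of the reduced energy and deduce Theorems \ref{teo:main} and \ref{teo:stab}. Theorem \ref{teo:jump} is proved in Section \ref{sec:jump}.

\section{The Meissner Profile}\label{sec:profile}

In this section and the next we assume \eqref{hyp}. We also assume $h>0$, since for $h=0$ Theorems \ref{teo:main} and \ref{teo:stab} are immediate with $(f,\Qv)=(1,0)$. We use the space of test functions
\[
\test:=H^1(\Omega;\R)\cap L^\infty(\Omega).
\]
It is an algebra, and the product of an element of $\test$ with an element of $H^1_0\cap L^\infty$ lies in $H_0^1$.

\subsection{A Constrained Vortex-Free Problem}

\begin{pro}[\textbf{Constrained minimization}]\label{pro:constrained}\mbox{}\\
The restriction of $\G$ to $\{(f,\Qv)\in\dom:\ f\text{ real},\ f\ge3/4\}$ has a minimizer with $f\le1$. The function $F=\hex-\curl\Qv$ belongs to $H^1_0(\Omega)$ and satisfies
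\begin{equation}\label{potential}
f^2\Qv=-\np F,\qquad|F|<h\quad\text{a.e.}
\end{equation}
Moreover,
\begin{align}
\int\big\{f^{-2}\nabla F\cdot\nabla\zeta+F\zeta\big\}&=\int\hex\zeta&&\text{for all }\zeta\in H^1_0(\Omega),\label{eqF}\\
\int\big\{\nabla f\cdot\nabla\zeta+|\Qv|^2f\zeta\big\}&\ge\kappa^2\int f\big(1-f^2\big)\zeta&&\text{for all }\zeta\in\test,\ \zeta\ge0.\label{ineqf}
\end{align}
\end{pro}

\begin{proof}
By truncation there is a minimizing sequence with $3/4\le f_n\le1$. Then $f_n$ is bounded in $H^1$, and $\Qv_n$ and $\curl\Qv_n$ are bounded in $L^2$. Along a subsequence they converge weakly in these spaces and $f_n\to f$ a.e. It follows that $f_n\Qv_n\rightharpoonup f\Qv$ in $L^2$, and $(f,\Qv)$ is a minimizer by lower semicontinuity. The variations $f+s\zeta$ with $s\ge0$ give \eqref{ineqf}.

Varying $\Qv$ gives
\[
\int f^2\Qv\cdot\Qv'=\int F\curl\Qv'\qquad\text{for all }\Qv'\in C_c^\infty(\R^2;\R^2).
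\]
Hence the extension of $F$ by zero belongs to $H^1(\R^2)$ and satisfies $\np F=-\mathbf 1_\Omega f^2\Qv$. Since $\Omega$ is Lipschitz, $F\in H_0^1(\Omega)$. Equation \eqref{eqF} is the weak form of $\curl\Qv=\hex-F$.

Testing \eqref{eqF} with $(\pm F-h)_+$ gives $|F|\le h$. The functions $h\mp F$ are thus nonnegative weak supersolutions for the uniformly elliptic operator $-\dive(f^{-2}\nabla\,\cdot\,)+1$. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, such a supersolution on a connected open set either vanishes identically or is positive a.e. The first alternative is excluded because $F\in H_0^1(\Omega)$ and $h>0$.
\end{proof}

From now on $(f,\Qv)$ denotes a fixed minimizer given by Proposition \ref{pro:constrained}.

\subsection{Pointwise Estimates}

We introduce the normalized quantities
\[
t:=|F|/h\in[0,1),\qquad\delta:=4h^2\in(0,1],
\]
and three functions of $(f,t)\in[3/4,1]\times[0,1)$:
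\begin{equation}\label{abT}
\alpha:=f^3-\tfrac23,\qquad\beta:=f^3-\tfrac12\big(1+t^2\big),\qquad T:=3f\big(1-f^2\big)-2t(1-t).
\end{equation}
The function \eqref{w} belongs to $\test$ and is the convex combination
\begin{equation}\label{convex}
w=(1-\delta)\alpha+\delta\beta .
\end{equation}
We shall twice use the inequality
\begin{equation}\label{elem}
1-f^2\ge\tfrac23\big(1-f^3\big),
\end{equation}
which follows from $1-3f^2+2f^3=(1-f)^2(1+2f)$.

\begin{lem}[\textbf{Sign of $T$}]\label{lem:T}\mbox{}\\
Let $3/4\le f\le1$ and $0\le t<1$. If $\alpha\le0$ or $\beta\le0$, then $T>0$.
\end{lem}

\begin{proof}
The function $f(1-f^2)$ is decreasing on $[3/4,1]$. If $\alpha\le0$, then $f<7/8$, so that
\[
3f\big(1-f^2\big)>\tfrac{315}{512}>\tfrac12\ge2t(1-t).
\]
If $\beta\le0$, then $f\le f_1:=\big((1+t^2)/2\big)^{1/3}<1$. Since $f_1>t^{1/3}\ge\sqrt t$ and $1+t\ge2\sqrt t$, we have $f_1(1+t)>2t$. Applying \eqref{elem} to $f_1$, we find
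\[
3f\big(1-f^2\big)\ge3f_1\big(1-f_1^2\big)\ge2f_1\big(1-f_1^3\big)=f_1(1+t)(1-t)>2t(1-t).\qedhere
\]
\end{proof}

The next result is a maximum principle for a combination of the unknowns, in the manner of the classical $P$-function method \cite{Sp}.

\begin{pro}[\textbf{Lower bound on the density}]\label{pro:w}\mbox{}\\
For every nonnegative $\zeta\in\test$,
\begin{equation}\label{super}
\int f^{-2}\nabla w\cdot\nabla\zeta\ge2h^2\int T\zeta .
\end{equation}
Moreover $w\ge0$ a.e., so that \eqref{lower} holds, and
\begin{equation}\label{eqf}
\int\big\{\nabla f\cdot\nabla\zeta+|\Qv|^2f\zeta\big\}=\kappa^2\int f\big(1-f^2\big)\zeta\qquad\text{for all }\zeta\in\test .
\end{equation}
\end{pro}

\begin{proof}
We have $f^{-2}\nabla w=3\nabla f-4f^{-2}F\nabla F$. Testing \eqref{eqF} with $F\zeta\in H_0^1$ and using $|\nabla F|=f^2|\Qv|$, we obtain
\[
-\int f^{-2}F\nabla F\cdot\nabla\zeta=\int\big\{f^2|\Qv|^2-F(\hex-F)\big\}\zeta .
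\]
Together with \eqref{ineqf} this gives
\[
\int f^{-2}\nabla w\cdot\nabla\zeta\ge\int\Big\{f(4f-3)|\Qv|^2+3\kappa^2f\big(1-f^2\big)-4F(\hex-F)\Big\}\zeta .
\]
The first term on the right is nonnegative. For the other two we use $\kappa^2=2\Hc^2\ge2h^2$ and $F(\hex-F)\le h^2t(1-t)$. This proves \eqref{super}.

Now choose $\zeta=\max(-w,0)$. The left side of \eqref{super} equals $-\int f^{-2}|\nabla\zeta|^2\le0$. Where $\zeta>0$, one of $\alpha,\beta$ is negative by \eqref{convex}, so $T>0$ by Lemma \ref{lem:T}. Hence $\zeta=0$ a.e., that is, $w\ge0$. The first inequality in \eqref{lower} follows from $h\le1/2$.

In particular $f\ge2^{-1/3}>3/4$. For any $\zeta\in\test$ the variations $f+s\zeta$ are therefore admissible for small $s$ of either sign, which gives \eqref{eqf}.
\end{proof}

\section{Global Minimality of the Meissner State}\label{sec:min}

\subsection{Energy Decoupling}

For $u\in H^1(\Omega;\C)\cap L^\infty$ and $\av\in X$ we set
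\begin{equation}\label{jmu}
D:=\nabla-i\av,\qquad\jv:=\im(\bar uDu),\qquad\mu:=2\im\big(\overline{D_1u}\,D_2u\big).
\end{equation}
Then $\jv\in L^2$ and $|\mu|\le|Du|^2\in L^1$. The following identity is standard. We check it at the regularity needed here.

\begin{lem}[\textbf{Integration by parts}]\label{lem:ipp}\mbox{}\\
For every real $G\in H_0^1(\Omega)\cap L^\infty(\Omega)$,
\begin{equation}\label{ipp}
\int\np G\cdot\jv=-\int G\big(\mu-|u|^2\curl\av\big).
\end{equation}
\end{lem}

\begin{proof}
We may assume $G\in C_c^\infty(\Omega)$, because a general $G$ is the limit, in $H^1$ and a.e., of a uniformly bounded sequence of such functions. Expanding the definitions gives
\[
\jv=\im(\bar u\nabla u)-|u|^2\av,\qquad\mu=2\im(\partial_1\bar u\,\partial_2u)-\av\cdot\np|u|^2 .
\]
Smooth approximation of $u$ in $H^1$ yields
\[
\int\np G\cdot\im(\bar u\nabla u)=-2\int G\im(\partial_1\bar u\,\partial_2u).
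\]
Since $G|u|^2\in H_0^1$, we also have
\[
\int|u|^2\av\cdot\np G=-\int G|u|^2\curl\av-\int G\,\av\cdot\np|u|^2 .
\]
Subtracting the last two identities proves \eqref{ipp}.
\end{proof}

\begin{pro}[\textbf{Decoupling around the Meissner state}]\label{pro:dec}\mbox{}\\
Let $(\psi,\Av)\in\dom$ with $|\psi|\le1$, and define $u:=\psi/f$, $\av:=\Av-\Qv$ and $v:=1-|u|^2$. Then \eqref{decoupling} holds, with the notation \eqref{jmu}.
\end{pro}

\begin{proof}
Since $f\ge3/4$, we have $u\in H^1\cap L^\infty$ and $v\in\test$. Put $b:=\curl\av$. From $(\nabla-i\Av)\psi=u\nabla f+fDu-if\Qv u$ we get
\[
|(\nabla-i\Av)\psi|^2-|\nabla f|^2-f^2|\Qv|^2=f^2|Du|^2-2f^2\Qv\cdot\jv-\nabla f\cdot\nabla(fv)-|\Qv|^2f^2v .
\]
The other two terms of the energy density change by
\begin{align*}
\tfrac{\kappa^2}{2}\big(1-|\psi|^2\big)^2-\tfrac{\kappa^2}{2}\big(1-f^2\big)^2&=\kappa^2f^2\big(1-f^2\big)v+\Hc^2f^4v^2,\\
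(\curl\Av-\hex)^2-F^2&=b^2-2Fb .
\end{align*}
After integration, the three terms that are linear in $v$ cancel, by \eqref{eqf} with $\zeta=fv$. By \eqref{potential} and Lemma \ref{lem:ipp},
\[
-2\int f^2\Qv\cdot\jv=2\int\np F\cdot\jv=-2\int F\mu+2\int F(1-v)b .
\]
Therefore
\[
\G[\psi,\Av]-\G[f,\Qv]=\int\Big\{f^2|Du|^2-2F\mu+\Hc^2f^4v^2+b^2-2Fvb\Big\},
\]
and completing the square in $b$ gives \eqref{decoupling}.
\end{proof}

\subsection{Positivity of the Reduced Energy}

We shall bound the right side of \eqref{decoupling} from below by means of the scalar quadratic form
\begin{equation}\label{K}
\K[v]:=\int\Big\{\big(\tfrac14f^4-F^2\big)|\nabla v|^2+h^2z\,v^2\Big\},\qquad z:=f^4-t^2 .
\end{equation}
The bound $w\ge0$ does not determine the sign of $z$. It does imply the following inequalities, in which
\begin{equation}\label{N}
N:=zw+\tfrac29(1-\delta)T .
\end{equation}

\begin{lem}[\textbf{Pointwise inequalities}]\label{lem:alg}\mbox{}\\
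Let $3/4\le f\le1$, $0\le t<1$ and $0<\delta\le1$, and suppose that $w=(1-\delta)\alpha+\delta\beta\ge0$. Then
\begin{equation}\label{gradcoef}
f^6-\delta f^2t^2\ge\tfrac49(1-\delta).
\end{equation}
If $\delta=1$, then $z>0$. If $\delta<1$, then $N>0$.
\end{lem}

\begin{proof}
\emph{Step 1: proof of \eqref{gradcoef}.} We have $f^6-\frac49=\alpha(f^3+\frac23)$ and $(1-\delta)\alpha\ge-\delta\beta$. Hence
\begin{align*}
f^6-\delta f^2t^2-\tfrac49(1-\delta)&=(1-\delta)\alpha\big(f^3+\tfrac23\big)+\delta\big(f^6-f^2t^2\big)\\
&\ge\delta\Big[f^6-f^2t^2-\beta\big(f^3+\tfrac23\big)\Big]\\
&=\delta\Big[\tfrac16\big(1-t^2\big)\big(2-f^3\big)+\tfrac13t^2(1-f)\big(2+2f-f^2\big)\Big]\ge0 .
\end{align*}

\emph{Step 2: if $\beta\ge0$, then $z>0$.} Indeed $f^3\ge(1+t^2)/2>t$, so $f^4\ge f^6>t^2$. This settles the case $\delta=1$, in which $w=\beta$.

\emph{Step 3: if $\alpha>0$, then $S:=z\alpha+\frac29T>0$.} Put $y:=1-t\in(0,1]$ and $s:=1-f^3\in[0,\frac13)$, so that $\alpha=\frac13-s$. Since
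\[
z=-\big(1-f^4\big)+2y-y^2,\qquad T=3f\big(1-f^2\big)-2y+2y^2,
\]
we have
\[
S=\big(1-f^2\big)\Big[\tfrac23f-\alpha\big(1+f^2\big)\Big]+2\big(\tfrac19-s\big)y+\big(\tfrac19+s\big)y^2 .
\]
For $3/4\le f\le1$ one has $2f-1-f^3=(1-f)(f^2+f-1)\ge0$. The square bracket is therefore at least $\frac13(1+f^3)-2\alpha=\frac53s$. Also $1-f^2\ge\frac23s$ by \eqref{elem}. Thus
\begin{equation}\label{S}
S\ge\tfrac{10}9s^2+2\big(\tfrac19-s\big)y+\big(\tfrac19+s\big)y^2 .
\end{equation}
This is positive if $s\le\frac19$. If $\frac19<s<\frac13$, then
\[
0<s-\tfrac19<\tfrac23s\qquad\text{and}\qquad s-\tfrac19<\tfrac53s\big(s+\tfrac19\big).
\]
The last inequality holds because $45s^2-22s+3$ has negative discriminant. Multiplying the two gives $(s-\frac19)^2<\frac{10}9s^2(s+\frac19)$. The quadratic polynomial in $y$ on the right of \eqref{S} then has no real root, so again $S>0$.

\emph{Step 4: if $\delta<1$, then $N>0$.} This is clear from \eqref{N} if $z>0$ and $T>0$. Two cases remain.
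\begin{itemize}
\item If $z\le0$, then $\beta<0$ by Step 2, and $w\ge0$ forces $\alpha>0$.
\item If $T\le0$, then $\alpha>0$ and $\beta>0$ by Lemma \ref{lem:T}, and $z>0$ by Step 2.
\end{itemize}
In both cases $\alpha>0$ and $z\beta\ge0$. Hence $N=(1-\delta)S+\delta z\beta>0$ by Step 3.
\end{proof}

Since $F^2=\delta t^2/4$, Proposition \ref{pro:w} and \eqref{gradcoef} show that the Meissner profile satisfies
\begin{equation}\label{gradcoef2}
\tfrac14f^4-F^2\ge\tfrac19(1-\delta)f^{-2}\ge0\qquad\text{a.e.\ in }\Omega .
\end{equation}

\begin{pro}[\textbf{Positivity of $\K$}]\label{pro:K}\mbox{}\\
For every $v\in\test$ that is not zero a.e., $\K[v]>0$.
\end{pro}

\begin{proof}
If $\delta=1$, then $z>0$ a.e.\ by Lemma \ref{lem:alg}, and the claim follows from \eqref{gradcoef2}.

Let $\delta<1$. We derive a Hardy inequality from \eqref{super} by the classical supersolution argument. For $\eps>0$, the function $\zeta=v^2/(w+\eps)$ is a nonnegative element of $\test$, and
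\[
\nabla w\cdot\nabla\zeta=|\nabla v|^2-\Big|\nabla v-\frac{v\nabla w}{w+\eps}\Big|^2\le|\nabla v|^2 .
\]
Inserting it in \eqref{super} gives
\begin{equation}\label{hardy}
\int f^{-2}|\nabla v|^2\ge2h^2\int\frac{T}{w+\eps}\,v^2 .
\end{equation}
By \eqref{gradcoef2} and \eqref{hardy},
\[
\K[v]\ge h^2\int\Big(z+\frac29\,\frac{(1-\delta)T}{w+\eps}\Big)v^2=h^2\int\frac{N+\eps z}{w+\eps}\,v^2 .
\]
The last fraction is at least $-1$, because $N>0$, $z\ge-1$ and $w\ge0$. As $\eps\to0$ it tends to $+\infty$ where $w=0$. Elsewhere it tends to $N/w$, which is at least $N$ because $w\le1$. Fatou's lemma gives
\[
\K[v]\ge h^2\int Nv^2>0 .\qedhere
\]
\end{proof}

\subsection{Uniqueness and Absence of Vortices}

\begin{proof}[Proof of Theorems \ref{teo:main} and \ref{teo:stab}]
Let $(\psi,\Av)\in\dom$ with $|\psi|\le1$, and keep the notation of Proposition \ref{pro:dec}. From $\bar uDu=-\frac12\nabla v+i\jv$ we obtain
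\begin{equation}\label{polar}
|u|^2|Du|^2=\tfrac14|\nabla v|^2+|\jv|^2,\qquad|u|^2\mu=-\np v\cdot\jv .
\end{equation}
Since $|\psi|^2=f^2|u|^2$, it follows that
\[
|\psi|^2\big(f^2|Du|^2-2F\mu\big)=\big|f^2\jv+F\np v\big|^2+\big(\tfrac14f^4-F^2\big)|\nabla v|^2 .
\]
Both terms on the right are nonnegative by \eqref{gradcoef2}, and $|\psi|\le1$. Hence
\begin{equation}\label{kinetic}
f^2|Du|^2-2F\mu\ge\big(\tfrac14f^4-F^2\big)|\nabla v|^2
\end{equation}
a.e.\ on $\{u\ne0\}$. On $\{u=0\}$ we have $\nabla u=0$ a.e., so both sides of \eqref{kinetic} vanish there.

We insert \eqref{kinetic} in \eqref{decoupling} and write $\Hc^2f^4-F^2=(\Hc^2-h^2)f^4+h^2z$. The result is
\begin{equation}\label{final}
\G[\psi,\Av]-\G[f,\Qv]\ge\K[v]+\big(\Hc^2-h^2\big)\int f^4v^2+\int(\curl\av-Fv)^2 .
\end{equation}
Here $\K[v]\ge0$ by Proposition \ref{pro:K}, while
\[
f^2v=f^2-|\psi|^2,\qquad\curl\av-Fv=\curl\Av-\hex+F|\psi|^2/f^2 .
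\]
This proves Theorem \ref{teo:stab}. It also shows that $(f,\Qv)$ minimizes $\G$ on $\dom$, and \eqref{lower} was proved in Proposition \ref{pro:w}.

Finally, let $(\psi,\Av)$ be any minimizer. Then $|\psi|\le1$ and the left side of \eqref{final} vanishes. Proposition \ref{pro:K} gives $v=0$, and the last term of \eqref{final} then gives $\curl\av=0$. By \eqref{polar} we have $\mu=0$, so \eqref{decoupling} reduces to $\int f^2|Du|^2=0$. Write $\av=\nabla\chi$ with $\chi\in H^1(\Omega;\R)$. Then $\nabla(e^{-i\chi}u)=0$ and $|u|=1$, so after adding a constant to $\chi$ we have $u=e^{i\chi}$. Thus $(\psi,\Av)=(e^{i\chi}f,\Qv+\nabla\chi)$, which completes the proof of Theorem \ref{teo:main}.
\end{proof}

\section{Field Expulsion and its Breakdown}\label{sec:jump}

In this section $\kappa\le1/\sqrt2$ and $\hex\equiv h>0$. We use the cut-off function $\eta:=(1-d)_+$, which equals $1$ on $\partial\Omega$ and satisfies $0\le\eta\le\mathbf 1_\Sigma$ and $|\nabla\eta|\le\mathbf 1_\Sigma$ a.e.\ in $\Omega$.

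\begin{proof}[Proof of Theorem \ref{teo:jump}]
\emph{The case $h\le\Hc$.} By Theorem \ref{teo:main}, $|\psi|=f$ and $B=h-F$. Testing \eqref{eqF} with the negative part of $F$ gives $F\ge0$. Together with \eqref{potential} this shows that $0\le B\le h$. Equation \eqref{eqF} can be rewritten as
\begin{equation}\label{eqB}
\int\big\{f^{-2}\nabla B\cdot\nabla\zeta+B\zeta\big\}=0\qquad\text{for all }\zeta\in H_0^1(\Omega).
\end{equation}
Thus $B$ minimizes $I[g]:=\int\{f^{-2}|\nabla g|^2+g^2\}$ over $g\in h+H_0^1(\Omega)$. Choosing $\zeta=h-B$ in \eqref{eqB}, and using $f^{-2}\le2^{2/3}<2$, we get
\[
h\int B=I[B]\le I[h\eta]\le3h^2|\Sigma| .
\]
This is the first bound in \eqref{below}. The third follows from $\G[f,\Qv]\le\G[1,0]=h^2|\Omega|$, which yields
\[
\Hc^2\int\big(1-f^2\big)^2\le h^2|\Omega|-\int(h-B)^2\le2h\int B\le6h^2|\Sigma| .
\]

For the second bound, let $\xi:=d$ on $\Sigma$ and $\xi:=e^{(d-1)/2}$ on $\Omega\setminus\Sigma$. This function is Lipschitz and vanishes on $\partial\Omega$. Taking $\zeta=\xi^2B$ in \eqref{eqB} gives
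\[
\int\big\{f^{-2}|\nabla(\xi B)|^2+\xi^2B^2\big\}=\int f^{-2}|\nabla\xi|^2B^2\le2h^2|\Sigma|+\frac12\int_{\Omega\setminus\Sigma}\xi^2B^2 .
\]
Absorbing the last term in the left side proves the claim.

\medskip
\emph{The case $h>\Hc$.} We localize Bogomolny's argument \cite{Bo}. Let $\rho:=|\psi|^2\le1$ and $\theta:=1-\eta^2\in H_0^1\cap L^\infty$. Define $D$, $\jv$ and $\mu$ by \eqref{jmu} with $(u,\av)=(\psi,\Av)$. Since $2\Hc\le1$ and $|\mu|\le|D\psi|^2$,
\[
|D\psi|^2\ge2\Hc\theta\mu+\eta^2|D\psi|^2 .
\]
Lemma \ref{lem:ipp} gives $\int\theta\mu=\int\theta\rho B-\int\np\theta\cdot\jv$, and
\[
2\Hc\big|\np\theta\cdot\jv\big|\le4\Hc\,\eta\,|\nabla\eta|\,|D\psi|\le\eta^2|D\psi|^2+4\Hc^2\,\mathbf 1_\Sigma .
\]
Consequently
\[
\int|D\psi|^2\ge2\Hc\int\theta\rho B-4\Hc^2|\Sigma| .
\]
The normal state has energy $\Hc^2|\Omega|$. By minimality,
\begin{align*}
0\ge\G[\psi,\Av]-\Hc^2|\Omega|&\ge\int\Big\{(B-h)^2+2\Hc\theta\rho(B-h)+\Hc^2\rho^2\Big\}\\
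&\qquad+2\Hc\int(h\theta-\Hc)\rho-4\Hc^2|\Sigma| .
\end{align*}
The first integrand is nonnegative because $0\le\theta\le1$. As $\theta=1$ outside $\Sigma$, we conclude that
\[
(h-\Hc)\int_{\Omega\setminus\Sigma}\rho\le3\Hc|\Sigma| .
\]
Together with $\int_\Sigma\rho\le|\Sigma|$ this is the first bound in \eqref{above}. The second follows from $\G[\psi,\Av]\le\Hc^2|\Omega|$, which gives
\[
\int(B-h)^2\le\Hc^2\int\big(2\rho-\rho^2\big)\le\kappa^2\int\rho .\qedhere
\]
\end{proof}

\end{document}
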